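\documentclass[12pt]{amsart}
\usepackage{amssymb,amsfonts}

\newtheorem{thm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\bdry}{\partial}
\newcommand{\HF}{\widehat{HF}}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\slope}{slope}

\begin{document}

\title[The existence of tight contact structures]{The existence of tight
contact structures on hyperbolic 3-manifolds of bounded volume}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We prove that, for every $V$, all but finitely many closed orientable
hyperbolic 3-manifolds of volume at most $V$ carry a tight contact
structure, for at least one orientation.
\end{abstract}

\maketitle

In 1983, Gabai~\cite{Ga1} constructed a taut foliation on every closed,
oriented, irreducible 3-manifold with positive first Betti number.
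Eliashberg and Thurston~\cite{ET} later perturbed such foliations into
tight contact structures. The existence problem for tight contact
structures has since been solved for irreducible toroidal
manifolds~\cite{Co,HKM1} and for Seifert fibered spaces~\cite{LS2}, some
of which have no tight contact structure with one of their
orientations~\cite{EH}. It is open for hyperbolic rational homology
spheres. In this paper we solve it, up to orientation, with finitely many
exceptions in each range of volume. One of our main tools is the theorem
of Ghiggini, Honda and Van Horn-Morris~\cite{GHV} that torsion kills the
contact invariant.

We say that an orientable 3-manifold {\em carries a tight contact
structure} if it has a cooriented tight contact structure, which may be
positive or negative.

\begin{thm}[Existence Theorem]\label{volume}
For every $V$, all but finitely many closed orientable hyperbolic
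3-manifolds of volume at most $V$ carry a tight contact structure.
\end{thm}

\begin{thm}\label{filling}
Let $N$ be a compact orientable 3-manifold with nonempty boundary whose
interior is hyperbolic of finite volume. After finitely many slopes are
excluded on each component of $\bdry N$, every closed Dehn filling of $N$
carries a tight contact structure.
\end{thm}

The proof does not let us prescribe the orientation, and it gives no bound
on the number of exceptions. Theorem~\ref{filling} without hyperbolicity
would contain the whole existence problem, since $1/n$ and $-1/n$ surgery
on two parallel copies of a knot gives back the original manifold.

Earlier existence results for Dehn fillings concern special manifolds or
special slopes. Floer homology was applied to surgeries on knots in
\cite{LS1,HP,MT,LWZ}, and to open books in \cite{HKM2}. Taut foliations
were constructed near the slope of a fiber or a Seifert surface in
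\cite{Ro,KaR,LR}. Massoni and Zung~\cite{MZ} recently studied the
multislopes of foliations and contact structures transverse to a given
flow, and identified planar surfaces as the obstruction to changing them.
The multislopes near the boundary of a planar surface are also the
hardest ones here. We treat them in two ways. One is an induction on Floer
ranks, modeled on the proof of Serre's vanishing theorem by hyperplane
sections. The other is to construct a positive contact structure on the
manifold itself, and a matching negative one only on finite covers. There
we use the device, found in \cite{Ga1}, of moving holonomy along arcs in
leaves. We move it outwards, as in the Ponzi schemes of \cite{BW}.

All Floer homology groups have coefficients in $\Z/2$. We write
$c(\xi)\in SFH(-M,-\Gamma)$ for the invariant of a contact structure with
convex boundary \cite{HKM3}. Attaching a contact layer $\zeta$ to
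$\bdry M$ induces a gluing map, which is functorial and preserves contact
invariants \cite{HKM4,JZ}. The following statement is the main step of
\cite{GHV}.

\begin{thm}[\cite{GHV}]\label{torsion}
If $\zeta$ is the universally tight contact structure on $T^2\times[0,1]$
obtained from a basic slice by adding a $2\pi$-twist, then $c(\zeta)=0$.
\end{thm}

The gluing map of $\zeta$ is then zero as well, since it factors through
$x\mapsto x\otimes c(\zeta)$.

We use the terminology of \cite{Ho} for convex surfaces and that of
\cite{Ga1} for sutured manifolds. A boundary torus is oriented so that,
for a positive contact structure, the slopes of parallel tori turn
counterclockwise as one moves outwards. The intersection number on it is
written $u\cdot v$. For a primitive class $v$, let $\Gamma_v$ consist of
two curves parallel to $v$.

\begin{lemma}\label{curves}
Let $M$ have torus boundary and $b_1(M)=1$, and let $F$ be a surface
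generating $H_2(M,\bdry M)$. Put $h(v)=\dim\HF(M(v))$ and
$d(v)=\dim SFH(M,\Gamma_v)$. There is a finite list of primitive classes
$s_i\in H_1(\bdry M)$, the {\em sides} of $M$, such that:
\begin{enumerate}
\item $h(v)=\sum_i|v\cdot s_i|$ if $v$ is not parallel to $\bdry F$;
\item $d-h$ is constant on any sector of directions that contains neither
a side nor $\bdry F$;
\item $|s_i\cdot\bdry F|\leq\chi_-(F)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Hanselman, Rasmussen and Watson \cite{HRW1,HRW2} associate to $M$ immersed
curves with local systems in the punctured torus. The numbers $h(v)$ and
$d(v)$ are their minimal intersection numbers with a circle of direction
$v$, and with an arc of direction $v$ ending at the puncture. Pull the
curves tight. Each becomes a geodesic parallel to $\bdry F$ or a polygon
with vertices at the puncture. Let the $s_i$ be the primitive segments of
these, repeated according to the ranks of the local systems. This gives
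(1). Away from the puncture the arc meets a segment $s_i$ of a polygon
$|v\cdot s_i|-1$ times, and the count near the puncture depends only on
the position of $\pm v$ among the $\pm s_i$. This gives (2). Finally, the
heights of the vertices of a polygon, measured by intersection with
$\bdry F$, differ by at most $\chi_-(F)$; see \cite[Section~5]{HRW2}.
\end{proof}

Call a slope $\alpha$ {\em regular} for $M$ if, for some $\delta$ with
$\alpha\cdot\delta=1$, the sector $\{a\alpha+b\delta:|b|\leq|a|\}$
contains neither a side nor $\bdry F$. The function $d$ is then affine on
the primitive classes of this sector with $a>0$.

Now let $N$ be as in Theorem~\ref{filling}, with boundary tori
$T_1,\dots,T_k$. Consider a sequence of fillings
$Y_n=N(\alpha_1,\dots,\alpha_k)$ which are rational homology spheres, and
in which the length of every $\alpha_j$ tends to infinity. We usually omit
$n$ from the notation, and we pass to subsequences freely. Thus the
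direction of $\alpha_j$ converges to that of some
$\theta_j\in H_1(T_j;\R)$, and is never equal to it. If this direction is
rational, we take $\theta_j$ to be primitive. Choose real classes $\mu_j$
with $\theta_j\cdot\mu_j=1$, parallel to the slopes of one fixed member of
the sequence. We say that $\theta_j+r\mu_j$ has {\em slope} $r$, and write
$r_j$ for the slope of $\alpha_j$, so that $r_j\to0$.

A class in $H_2(N,\bdry N;\R)$ is determined by its boundary
$\sum(x_j\theta_j+y_j\mu_j)$. These boundaries form a Lagrangian subspace,
given by an equation $y=Ax$ with $A$ symmetric. Put $K=\ker A$. Let $J^+$
(resp.\ $J^-$) be the set of $j$ for which $\theta_j$ is rational and
$r_j>0$ (resp.\ $r_j<0$). We may assume that these sets do not depend on
$n$. Reversing the orientation of $N$ interchanges them. Let
$K^\pm\subset K$ consist of the vectors supported on $J^\pm$.

A {\em circuit} is a minimal support of a nonzero vector of $K$, and a set
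of indices is {\em independent} if it contains no circuit. A circuit
$J\subset J^+\cup J^-$ is {\em spherical} if filling $T_j$ along
$\theta_j$ for all $j\in J$ gives a manifold with a nonseparating sphere.
If $K=K^+\oplus K^-$, then every circuit lies in $J^+$ or in $J^-$.

\begin{proof}[Proof of Theorems~\ref{volume} and~\ref{filling}]
By the theorem of J{\o}rgensen and Thurston~\cite{Th}, an infinite family
of closed hyperbolic manifolds of bounded volume contains a sequence of
fillings of a single $N$ in which all the lengths tend to infinity. So for
both theorems it suffices to show that some member of such a sequence
$Y_n$ carries a tight contact structure. For large $n$, all manifolds
obtained by performing some of the fillings are hyperbolic. By
\cite{Ga1,ET} we may assume that each $Y_n$ is a rational homology sphere.

If $K\neq K^+\oplus K^-$, we apply Lemma~\ref{mixed} below. Suppose that
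$K=K^+\oplus K^-$. If all the $\theta_j$ are rational and some circuit is
not spherical, we apply Lemma~\ref{nonspherical}. In the remaining case,
Lemma~\ref{findregular} shows that some $\alpha_i$ is regular for the
manifold obtained by filling the other tori, and Lemma~\ref{regular} shows
that a filling along a regular slope carries a tight contact structure.
\end{proof}

We begin with the Floer-theoretic lemmas. The pairing in the first one is
a sutured analog of a result of Lin~\cite{Li} on taut foliations.

\begin{lemma}\label{pair}
Let $M$ be irreducible, with incompressible torus boundary and
$b_1(M)=1$, and let $\alpha$ be a slope other than the rational longitude.
There are positive contact structures $\xi_+$ on $M$ and $\xi_-$ on $-M$,
with dividing set $\Gamma_\alpha$, such that
$\langle c(\xi_+),c(\xi_-)\rangle=1$ under the duality pairing. In each of
them the boundary has a collar which is a basic slice.
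\end{lemma}

\begin{proof}
Let $F$ be a norm-minimizing generator of $H_2(M,\bdry M)$. The manifold
$(M,\Gamma_\alpha)$ has a taut sutured hierarchy which starts with $F$, in
which no decomposing surface has closed components and every boundary
component crosses the sutures \cite[Lemma~4.5, Theorem~8.2]{Ju1}. We claim
that for each $(Q,\Gamma)$ in the hierarchy, $Q\times[0,1]$ has a Weinstein
structure for which $\bdry Q\times\{\frac12\}$ is convex with dividing set
$\Gamma$. For a product $\Sigma\times[-1,1]$ we take $\Sigma\times D^2$.

Suppose that the claim holds for the manifold $(Q',\Gamma')$ obtained by
decomposing $(Q,\Gamma)$ along $S$. Choose a singular foliation of
$\bdry Q$ which is divided by $\Gamma$ and crosses $\bdry S$ transversely,
from the side of $S^-$ to that of $S^+$. This is possible because each
component of $R_+\setminus\bdry S$ adjoins $\Gamma$, and so has a gradient
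field without sinks with the required boundary behavior; the case of $R_-$
is symmetric. Cut along $\bdry S$ and cap off with $S^+$ and $S^-$, both
foliated by the kernel of one Weinstein form on $S$. The result is a
foliation of $\bdry Q'$ divided by $\Gamma'$. By Giroux's flexibility
theorem~\cite{Gi} we may take it to be the characteristic foliation.

Now $S^\pm$ are disjoint copies of one Weinstein hypersurface in
$\bdry(Q'\times[0,1])$. By Avdek's theorem~\cite{Av}, attaching
$S\times D^2$ along them gives a Weinstein domain, whose boundary is the
Liouville connected sum. This domain is $Q\times[0,1]$. In the middle
surface, $S^+\cup S^-$ is replaced by $\bdry S\times[-1,1]$, foliated by
the intervals. We recover the chosen foliation of $\bdry Q$, and the claim
follows.

Let $\xi_\pm$ be the two halves of the boundary of $M\times[0,1]$. The
duality pairing is the map of the cobordism $M\times[0,1]$
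\cite[Theorem~1.1]{JZ}, and the map of a Weinstein filling sends the
contact invariant to $1$ \cite{Ju2}. Hence
$\langle c(\xi_+),c(\xi_-)\rangle=1$.

For $S=F$ we may choose the foliation so that $\bdry F$ is the transverse
pushoff of a Legendrian multicurve $\ell$ meeting $\Gamma_\alpha$
minimally, say in $2m$ points. Each half contains a copy of $F$ with only
positive singularities, so $sl(\bdry F)=-\chi(F)$. On a convex copy of $F$
bounded by $\ell$ we have
\[ sl(\bdry F)=-m-\chi(R_+)+\chi(R_-),\qquad
\chi(R_+)+\chi(R_-)=\chi(F)+m. \]
Thus $\chi(R_-)=m$. By tightness $R_-$ contains $m$ half-disks along
$\ell$. These give a bypass, and hence a basic slice.
\end{proof}

\begin{lemma}\label{regular}
Let $M$ be as in Lemma~\ref{pair}. If $\alpha$ is regular, then
$M(\alpha)$ carries a tight contact structure.
\end{lemma}

\begin{proof}
Write $H(v)=H(-v)=SFH(-M,-\Gamma_v)$. If $v\cdot w=1$, let
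$\rho_{v,w}\colon H(v)\to H(w)$ be the gluing map of the basic slice with
relative Euler class $w-v$. The other basic slice gives $\rho_{-v,-w}$.
The bypass exact triangle (see \cite{EVZ}) says that
\begin{equation}\label{triangle}
\ker\rho_{v,w}=\im\rho_{w-v,-v},\qquad
2\dim\ker\rho_{v,w}=d(v)+d(w-v)-d(w).
\end{equation}
Take $\delta$ as in the definition of regularity, and put
\[ v_m=\delta-m\alpha,\quad f_m=\rho_{\alpha,v_m},\quad
\sigma=\rho_{v_m,v_{m+1}},\quad g_m=\rho_{v_m,-\alpha}. \]
A prime will indicate that both vectors are negated. By the classification
of tight structures on $T^2\times[0,1]$ \cite{Ho}, we have
$\sigma f_m=f_{m+1}$, $g_{m+1}\sigma=g_m$ and $\sigma\sigma'=\sigma'\sigma$.
The maps $P=g_mf_m$ and $P'=g_m'f_m'$ are those of the two universally
tight half-twists. By (\ref{triangle}),
\[ \ker\sigma'=\im f_m\subset\im\sigma,\qquad \ker g_m=\im\sigma',\qquad
\ker f_m=\im g_{m+1}. \]
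Every statement below also holds with primed and unprimed maps exchanged.

We first show that {\em any product of two of the maps $P$, $P'$ is zero}.
Exactness gives $PP=0$. Put $u_i=\alpha+i(\alpha+\delta)$, so that
$f_{-2}=\rho_{u_0,u_1}$. By (\ref{triangle}), the kernel of
$\rho_{-u_i,-u_{i+1}}$ is the image of $\rho_{-\alpha-\delta,u_i}$. Hence
$f_{-2}$ maps $\ker f'_{-2}$ onto $\ker\rho_{-u_1,-u_2}$. These two spaces
have the same dimension, since $d$ is affine on $u_0,u_1,u_2$. Therefore
$\ker f_{-2}\cap\ker f'_{-2}=0$. Now $f'_{-2}P'P=0$ by exactness, and
$f_{-2}P'P=0$ by Theorem~\ref{torsion}. So $P'P=0$.

Next we show that {\em if $m\geq1$ and $x\in H(v_m)$ is killed by a power
of $\sigma\sigma'$, then $g_mx\in\im P$}. The equality
$d(\alpha+\delta)+d(\alpha-\delta)=2d(\alpha)$ and (\ref{triangle}) show
that $\ker\sigma$ and $\im\sigma'$ have the same dimension in $H(v_0)$, so
they are equal there. Suppose that $f_mz\in\im\sigma'$. Then
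$g_0f_0z=g_mf_mz=0$, so $f_0z\in\im\sigma'=\ker\sigma$, and $f_mz=0$. Thus
$\ker\sigma'\cap\im\sigma'=0$ in $H(v_m)$ for all $m\geq1$, and likewise
for $\sigma$. It follows that $\sigma'\sigma x=0$. Then
$\sigma x\in\im(\sigma f_m)$, so $x\in\im f_m+\ker\sigma$. Since $g_m$
kills $\ker\sigma$, we get $g_mx\in\im P$.

Take $\xi_\pm$ from Lemma~\ref{pair}. Removing a basic slice from $\xi_+$
leaves a contact structure $\xi$ with dividing set $\Gamma_{v_m}$, where
we may assume $m\geq1$. Thus $c(\xi_+)$ is $g_mc(\xi)$ or $g_m'c(\xi)$.
Extend $\xi$ over $M(\alpha)$ by the standard neighborhood of a Legendrian
knot $L$. If the result is overtwisted, then some stabilization of $L$ has
overtwisted complement, because smoothly isotopic Legendrian knots have a
common stabilization~\cite{DG}. So a power of $\sigma\sigma'$ kills
$c(\xi)$, and $c(\xi_+)$ is in the image of a half-twist.

The same argument applies to $\xi_-$ and $-M(\alpha)$. By
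\cite[Theorem~1.1]{JZ}, the pairing does not change if a layer glued to
$-M$ is glued to $M$ instead. So if both closed contact manifolds were
overtwisted, $\langle c(\xi_+),c(\xi_-)\rangle$ would factor through a
product of two half-twists. It would then be zero, a contradiction.
\end{proof}

\begin{lemma}\label{findregular}
Suppose that $K=K^+\oplus K^-$, and that some $\theta_j$ is irrational or
every circuit is spherical. Then for some $i$ and infinitely many $n$, the
slope $\alpha_i$ is regular for the manifold obtained by filling $T_j$
along $\alpha_j$ for all $j\neq i$.
\end{lemma}

\begin{proof}
We start with some linear algebra, which does not use hyperbolicity. Every
vector of $K$ is a sum, without cancellation, of at most $k$ vectors of
$K$ supported on circuits. Taking the largest of these, we see that all
small $\epsilon>0$ have the following property in the maximum norm. If
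$x\neq0$ and $|Ax|\leq\epsilon|x|$, then there is $z\in K$, supported on a
circuit, with $z_jx_j>0$ and $|x_j|>\epsilon|x|$ on that circuit.

Call slopes $\beta_j$ {\em allowed} if $|\beta_j|\leq\epsilon$, if
$\pm\beta_j\geq0$ on $J^\pm$, and if $\{j:\beta_j=0\}$ is independent. For
$x$ and $z$ as above, $y=Ax$ cannot satisfy $y_j=\beta_jx_j$ on the
circuit, since this would give $0=z\cdot y=\sum\beta_jx_jz_j\neq0$. There
are two consequences. First, a filling of all tori along allowed slopes is
a rational homology sphere. Second, if $y_j=\beta_jx_j$ for all $j\neq i$,
then $|x_i|+|y_i|\geq\epsilon|x|$. So let $M$ be obtained by filling all
tori except $T_i$ along allowed slopes, and let $\lambda$ be a unit vector
along its rational longitude. By Lemma~\ref{curves}(3),
\begin{equation}\label{sidebound}
|s\cdot\lambda|\leq C\quad\mbox{for every side $s$ of $M$,}
\end{equation}
where $C$ does not depend on the slopes. Moreover, the slope of $\lambda$
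is not an allowed value of $\beta_i$.

Apply this with $\beta_j=r_j$. If $i$ lies in no circuit, then the slope
of $\lambda$ is outside $[-\epsilon,\epsilon]$. If $i\in J^\pm$, then it
is outside $\pm(0,\epsilon]$. Hence $|\alpha_i\cdot\lambda|\to\infty$ if
$i$ lies in no circuit, or if $i\in J^\pm$ and
$|\theta_i\cdot\alpha_i|\to\infty$. In these cases choose $\delta$ with
$|\delta\cdot\lambda|\leq\frac12|\alpha_i\cdot\lambda|$. Every nonzero
integral class $v$ in the corresponding sector has
$|v\cdot\lambda|\geq\frac12|\alpha_i\cdot\lambda|$, so $\alpha_i$ is
regular by (\ref{sidebound}).

We may now assume that all $\theta_j$ are rational, that all circuits are
spherical, that each $\theta_j\cdot\alpha_j$ is constant, and that
$1\in J^+$. For $j\in J^+\setminus\{1\}$, the slopes $\alpha_j$ may be
assumed to differ by Dehn twists along $\theta_j$. They are then realized
by one fixed filling, followed by surgeries on a parallel curve of slope
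$\theta_j$. Replace $N$ by the complement of these curves in the filled
manifold. This attaches cable spaces to $N$, and does not change the
circuits, their sphericity, or the sets $J^\pm$. For $j\in J^+$ choose an
integral class $\nu_j$ with $\theta_j\cdot\nu_j=1$. We now have
$\alpha_j=\nu_j+m_j\theta_j$ with $m_j\to\infty$, for
$j\in J^+\setminus\{1\}$.

For an independent set $I\subset J^+$, let $h_I(m)$ be the rank of $\HF$
of the filling along $\theta_j$ on $I$, along $\nu_j+m_j\theta_j$ on
$J^+\setminus I$, and along $\alpha_j$ on $J^-$. We claim that {\em there
is $m_0$ such that, for all large $n$, the function $h_I$ is affine in
each $m_j$ on the region where all variables are at least $m_0$.}

We use downward induction on $I$. If $T_j$ is filled along $v$, surgery on
a parallel curve of slope $u$ gives an exact triangle~\cite{OSz1}. For a
suitable choice of orientation it reads
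\begin{equation}\label{surgery}
\HF(u)^{\oplus|u\cdot v|}\to\HF(v)\to\HF(v+(u\cdot v)u)\to\cdots,
\end{equation}
where the first manifold is the filling along $u$, summed with a lens
space. Fix $j\in J^+\setminus I$, take $u=\theta_j$ and
$v=\nu_j+m_j\theta_j$, and call the first map $\phi$.

Suppose that $I\cup\{j\}$ is not independent. Then the first manifold has
an $S^1\times S^2$ summand, and the other two are rational homology
spheres. The action of $H_1(S^1\times S^2)$ on the first group has kernel
equal to its image. By naturality of this action~\cite{OSz2}, the incoming
map lands in the kernel, and $\phi$ vanishes on the image. So both maps
have half the full rank, and $h_I$ is constant in $m_j$.

Suppose that $I\cup\{j\}$ is independent, and let $m_0$ be a large
constant that works for it. It suffices to show that $\phi=0$ once $m_j$
exceeds a uniform bound, for then $h_I$ increases by $h_{I\cup\{j\}}$ at
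each step. Consider another variable with $m_l\geq m_0+4$, and apply
(\ref{surgery}) to $T_l$ with
\[ v=\nu_l+m_l\theta_l,\qquad u=\nu_l+(m_l-2)\theta_l. \]
The third slope is $\nu_l+(m_l-4)\theta_l$. Since $h_{I\cup\{j\}}$ is
affine in $m_l$, the first map of this triangle is onto when $T_j$ is
filled along $\theta_j$. Maps of disjoint 2-handles commute, so $\phi$
vanishes for $m_l$ if it vanishes for $m_l-2$. We are left with the
finitely many cases in which $m_0\leq m_l\leq m_0+3$ for all $l\neq j$.

Fix one of these, and leave $T_j$ unfilled. We check that the slope of
$\lambda$ stays away from $0$ as $n\to\infty$. Otherwise, in the limit,
there is $x$ with $x_j=1$ and $Ax=\beta x$. Here $\beta$ is a diagonal
matrix whose entries vanish on $I\cup\{j\}\cup J^-$ and lie in
$(0,\epsilon]$ elsewhere. If $x'$ is the orthogonal projection of $x$ to
$K$, then
\[ x\cdot\beta x=(x-x')\cdot\beta x\leq C\,\beta x\cdot\beta x
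\leq C\epsilon\,x\cdot\beta x, \]
with $C$ depending only on $A$. So $\beta x=0$ and $x\in K$. The
$K^+$-component of $x$ is nonzero and supported on $I\cup\{j\}$, which is
impossible. Now (\ref{sidebound}) bounds the length of the sides whose
slope is near $0$. Hence there is a fixed interval $(0,\epsilon')$ which
contains the slope of no side. By Lemma~\ref{curves}(1),
$h(v+\theta_j)=h(v)+h(\theta_j)$ for $v$ with slope in this interval,
which means that $\phi=0$. The claim is proved.

Take $I=\emptyset$ and leave $T_1$ unfilled. By the claim and
Lemma~\ref{curves}(1), there is a fixed interval $(0,\epsilon')$ which
contains the slope of no side, nor that of $\lambda$. Choose $\delta$ with
$|\theta_1\cdot\delta|\leq\frac12|\theta_1\cdot\alpha_1|$. The slopes of
$\alpha_1\pm\delta$ are positive and tend to $0$, so $\alpha_1$ is regular
for large $n$.
\end{proof}

In the two remaining cases we construct universally tight contact
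structures. Let $M$ be a compact manifold bounded by tori, each with a
linear foliation by {\em vertical} circles. On $T_j$ these will not be
parallel to $\theta_j$. Use coordinates $(x,z)$ on each torus, with
$\bdry_z$ vertical. A line field transverse to the vertical has a slope,
given by the rotation number of its return map, and we compare slopes in
the interval of nonvertical directions.

If a line field has slope less than a rational slope $\alpha$, then there
is an everywhere steeper fibration by circles of slope $\alpha$. Indeed,
take the level sets of the average of $z-\alpha x$ along long leaf
segments. So a positive contact structure of boundary slope less than
$\alpha$ has an {\em extension} over the filling along $\alpha$: attach a
collar in which the line field turns to this fibration, and collapse the
circles.

Call a cooriented foliation $\F$ of $M$ {\em admissible} if its plane
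field is Lipschitz and transverse to the vertical circles, and every leaf
meets a closed transversal. It is a $C^0$-limit of positive and of
negative contact structures, by \cite{Bo,KR} applied to the double. Since
it is Lipschitz, the holonomy of a nearby plane field along a given
compact arc is close to that of $\F$.

A {\em strip} is a properly immersed rectangle, transverse to $\F$, which
meets $\bdry M$ in two opposite sides and is foliated by arcs joining
them. These sides are vertical segments, the {\em initial} and {\em final
windows}. The strip is {\em essential} if the arcs are not homotopic into
$\bdry M$. Suppose that a strip is embedded and that $\xi$ is a contact
structure close to $\F$. Then a thin neighborhood of any slightly smaller
strip is fibered by Legendrian arcs. So it has coordinates in which
\[ \xi=\ker(dt+a(s,y,t)\,dy),\qquad \bdry_sa\neq0, \]
where $s$ runs from one window to the other and $y$ is normal to the
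strip. Adding a compactly supported function of $(y,t)$ to $a$ preserves
the contact condition. We call this a {\em shift}. It composes the
boundary holonomy across the initial window with any prescribed
diffeomorphism supported in the smaller window. Otherwise it changes the
boundary foliation only near the final window.

\begin{lemma}\label{double}
An admissible foliation has a $C^0$-neighborhood $\mathcal U$ with the
following property. Let $M^*$ be a finite cover of $M$, and let $\xi_+$
and $\xi_-$ be obtained by shifts from the lifts of a positive and a
negative contact structure in $\mathcal U$. Suppose that on some of the
components of $\bdry M^*$ we are given rational slopes $\alpha$ with
$\slope(\xi_+)<\alpha<\slope(\xi_-)$. Then the extension of $\xi_+$ over
these fillings is tight.
\end{lemma}

\begin{proof}
Add forms dual to closed transversals in the interior to a form dual to
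the vertical circles in a collar. This gives a closed 2-form $\omega$,
positive on $\F$, which equals $\pm ds\wedge dx$ near $\bdry M$, where $s$
is the collar coordinate. Let $\mathcal U$ consist of the plane fields on
which $\omega$ is positive.

First suppose that there are no shifts. Extend $\xi_\pm$ over an outer
collar, turning them towards the vertical until they are $T^2$-invariant.
Choose a 1-form $\eta$ with $\eta\wedge\omega>0$, equal to $dz$ near the
boundary. As in \cite{ET}, for small $\varepsilon$ the form
$\Omega=\omega+\varepsilon\,d(t\eta)$ on $M^*\times[-1,1]$ is symplectic,
and positive on $\xi_\pm$ along $t=\pm1$. Round the corners invariantly.
Along the rounded part of the boundary, the kernel of $\Omega$ turns from
$\bdry_z$ to $-\bdry_z$, so $\xi_+$ and $\xi_-$ are joined by an invariant
contact structure transverse to this kernel.

We obtain a weakly fillable contact structure on the double of $M^*$, and
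$\Omega$ is exact on the tori. The two halves are joined by layers
$T^2\times[0,1]$ in which a line field turns monotonically from the
boundary foliation of $\xi_+$ to that of $\xi_-$, passing once through the
vertical. A shift is the end of a path of contact structures on the double
which have this description. By Gray's theorem, the same conclusions hold
when there are shifts.

Where $\slope(\xi_+)<\alpha<\slope(\xi_-)$, we may let the line field pass
through a fibration of slope $\alpha$ on each side of the vertical. Each
of the two fibrations is made linear by an isotopy along the vertical
circles. So the region between them is a standard $\pi$-twist, that is,
the Giroux domain of an annulus. By \cite[Theorem~6.1]{MNW}, weak
fillability is preserved when one removes a Giroux domain on which the
symplectic form is exact and collapses the Legendrian circles of its
boundary. The resulting closed contact manifold is tight, and it contains
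the extension of $\xi_+$.
\end{proof}

For large $n$ we regard $N$ as the complement, in the hyperbolic manifold
$Y_n$, of disjoint tubes around the core geodesics. The metrics on $N$
converge, and the radii of the tubes tend to infinity~\cite{Th}.

\begin{lemma}\label{cover}
For every $R$ there is $D$ such that the following holds for large $n$.
Every compact set $Z$ in the universal cover of $Y_n$ embeds in a finite
cover, in which the tubes $U_1,\dots,U_m$ that meet $Z$ can be ordered so
that:
\begin{enumerate}
\item each $U_i$ covers its image with as large a degree as we wish, and
its $R$-neighborhood is an embedded tube;
\item the set $B_i$ of points of $\bdry U_i$ within distance $R$ of
$U_1\cup\dots\cup U_{i-1}$ has diameter at most $D$ in $\bdry U_i$.
\end{enumerate}
\end{lemma}

\begin{proof}
Order the tubes in $\mathbb H^3$ that meet $Z$ by their distance from a
point $o$ outside all tubes. Let $p\in\bdry U_i$ be within $R$ of an
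earlier tube $U_l$, and let $p_0$ be the point of $U_i$ nearest to $o$.
The tubes are convex and $U_l$ is no farther from $o$ than $U_i$. Hence
the geodesic from $o$ to $p$ passes near $p_0$, and from there on it stays
within a bounded distance of both tubes. If $p$ were far from $p_0$, then
this geodesic would go deep into $U_i$, because the radius is large. This
is impossible, since the tubes are disjoint. So (2) holds in
$\mathbb H^3$.

Let $\gamma_i$ generate the stabilizer of $U_i$. Take the union of $Z$ and
the $R$-neighborhoods of the $U_i$, and divide the $i$th neighborhood by
$\gamma_i^e$. For large $e$, the ping-pong argument shows that this
compact space embeds in
$\mathbb H^3/\langle\gamma_1^e,\dots,\gamma_m^e\rangle$. Finitely
generated subgroups of $\pi_1(Y_n)$ are separable~\cite{Ag}, so it embeds
in a finite cover.
\end{proof}

A {\em route} on $\bdry U_i$ is an embedded closed curve made of leaf
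segments, all traveled in the same horizontal direction, and of vertical
jumps. Each jump lies in the interior of the initial window of a strip,
and the route does not otherwise meet that window. We say that the route
{\em uses} these strips.

Suppose that for each $n$ we have the following data. The manifold $M$ is
obtained from $N$ by filling some of the $T_j$ along $\alpha_j$, and has
an admissible foliation $\F$. There is a positive contact structure
$\xi_+$ on $M$, obtained by shifts from one in $\mathcal U$, with slope
less than $r_j$ on each $T_j\subset\bdry M$. Finally there is a family of
essential strips in $N$, whose lifts to the universal cover are embedded.
The number of these strips and the diameters of their lifts are bounded
independently of $n$.

Let $R$ be three times the bound on the diameters, and take $D$ from
Lemma~\ref{cover}. Enlarge $D$ so that lifted strips which start on
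$\bdry U_i$ at least $D$ apart are disjoint. We will choose routes on the
$\bdry U_i$ in order. Call $T_j$ {\em passable} if, for large $n$ and
large degree, whenever $\bdry U_i$ covers $T_j$ we can choose a route on
it which has slope greater than $r_j$, misses the final windows of the
strips used earlier, and uses pairwise disjoint substrips of lifts of our
strips that start outside $B_i$.

\begin{lemma}\label{routes}
Suppose that each $T_j\subset\bdry M$ is passable, or else contains no
window of the family and has $\slope(\F)>r_j$. Then for large $n$ the
extension of $\xi_+$ to $Y_n$ is universally tight.
\end{lemma}

\begin{proof}
Apply Lemma~\ref{cover} to a compact set $Z$, and choose the routes. By
geometric convergence, for large $n$ a lifted strip is embedded and joins
two different tubes. A strip that starts outside $B_i$ misses the earlier
tubes and the strips used on them. So all the strips used are disjoint,
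and no route meets any of their final windows.

Now choose a negative contact structure on $M$ so close to $\F$ that the
boundary leaves of its lift follow the segments of the routes closely.
After shifts along the strips used, it has a closed leaf isotopic to each
route. Its slope on each $\bdry U_i\subset\bdry M^*$ is then greater than
that of the meridian. By Lemma~\ref{double}, the contact structure on $Z$
is tight.
\end{proof}

The earlier final windows on $\bdry U_i$ lie in $B_i$. The following
remark often lets a route avoid $B_i$ altogether.

\medskip\noindent
$(*)$ {\em Given $E$ and a small $\kappa>0$, for large $n$ and large
degree there is a closed geodesic on $\bdry U_i$, with slope in
$[\kappa,2\kappa]$, whose $E$-neighborhood is an embedded annulus disjoint
from $B_i$.}
\medskip

Indeed, the slopes of the closed geodesics which meet the meridian once
become dense as the degree grows. For a slope in $[\kappa,2\kappa]$, the
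distance between adjacent strands is comparable to $\kappa$ times the
length of $\alpha_j$, and so tends to infinity.

The next lemma supplies strips. Fix a triangulation of $N$ with one vertex
on each $T_j$. In a normal surface, the {\em $\rho$-ball} about a normal
disk consists of the disks reached from it by crossing at most $\rho$
faces. The proof uses Plante's idea~\cite{Pl} that slow growth produces a
transverse measure.

\begin{lemma}\label{loop}
There is $\rho$ such that, in every connected two-sided essential normal
surface $F\subset N$ of least weight, every $\rho$-ball contains a loop
which is essential in $F$.
\end{lemma}

\begin{proof}
Number the disks of each type consecutively. Crossing a face changes the
number $i$ to $\pm i+c$, where $c$ belongs to a set of bounded
cardinality. So the number of disks in a $\rho$-ball is bounded by a
polynomial in $\rho$ that does not depend on $F$.

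If the lemma fails, there are arbitrarily large balls with no essential
loop. They are planar. By the growth bound we can shrink them so that they
are still arbitrarily large and the ratio of frontier to area tends to
$0$. Their normalized disk counts subconverge to a nonzero, nonnegative
solution $w$ of the matching equations with $\chi(w)=0$. So there is a
connected normal surface $G$ with $\chi(G)\geq0$ whose disk types all
occur in $w$. After doubling we may take $G$ to be two-sided. It is a
summand of $F$ far out in the sequence. But such a summand of a least
weight essential surface is essential, and in particular is not a sphere,
a disk, or boundary-parallel \cite[Theorem~4.1.36 and Section~6.3]{Ma}.
This contradicts the hyperbolicity of $N$.
\end{proof}

\begin{lemma}\label{mixed}
If $K\neq K^+\oplus K^-$, then infinitely many $Y_n$ carry a universally
tight contact structure.
\end{lemma}

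\begin{proof}
We first find a surface. Regard a multislope $\beta$ as a diagonal matrix,
and let $\iota(\beta)$ be the number of positive eigenvalues of $\beta-A$.
Put $\tau=\max_j|r_j|^{1/2}$. Let $\beta'$ agree with $r$ on $J^+$, and
have rational directions with slopes in $[-2\tau,-\tau]$ elsewhere. Let
$\beta''$ agree with $r$ on $J^-$, and have rational directions with
slopes in $[\tau,2\tau]$ elsewhere. First-order perturbation in $\tau$
gives
\[ \iota(\beta')\leq\iota(0)+\dim K^+<\iota(0)+\dim K-\dim K^-
\leq\iota(\beta''). \]
So, after reversing the orientation if necessary,
$\iota(\beta')\neq\iota(r)$. Lower the entries of $r$ to those of $\beta'$
one at a time, and stop at the first $\beta$ for which $\beta-A$ is
singular. All directions of $\beta$ are rational, since the last one moved
is a rational longitude. Take $0\neq x\in\ker(\beta-A)$, and let $M$ be
obtained by filling $T_j$ along $\alpha_j$ whenever $\beta_j=r_j$ or
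$x_j=0$. Some torus remains, because $b_1(Y_n)=0$.

A multiple of $x$ is represented by a norm-minimizing surface
$F\subset M$. It meets each $T_j\subset\bdry M$ in a nonempty, coherently
oriented family of curves of slope $\beta_j<r_j$. For these $j$, either
$\theta_j$ is irrational or $r_j<0$. Since $\beta_j\to0$, the length of
the components of $\bdry F$ tends to infinity.

Next we find the strips. Isotope $F$ to meet the filling tori in as few
meridian disks as possible. Then $F\cap N$ is essential, and we make its
components normal and of least weight~\cite{JR}. Because $T_j$ has only
one vertex, we may take $\bdry F\cap T_j$ to consist of equally spaced
straight lines. Choose an edge of $T_j$ not parallel to $\theta_j$, and
declare it vertical. Two consecutive points of $\bdry F$ on this edge have
parallel disks along all paths of length at most $2\rho+1$, with a bounded
number of exceptions. Indeed, only boundedly many gaps between normal
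disks fail to be products, and each is reached from boundedly many gaps on
the edge. So the edge contains a segment $W$, of length bounded below,
with no exceptions and with endpoints on $\bdry F$.

By Lemma~\ref{loop} there is an essential loop in $F\cap N$ of length at
most $2\rho+1$, based at a point of $W$, whose lift to the universal cover
of $F\cap N$ is embedded. Its parallel copies, and the rectangles between
them, form an immersed rectangle with two opposite sides equal to $W$. The
loop is not in $\pi_1(T_j)$, since otherwise it would be a power of a long
boundary component. The sheets are coherently cooriented, so they lie in
distinct planes of the universal cover, and the rectangle lifts to an
embedding.

Cut $M$ along $F$. The rectangles between the sheets have a neighborhood
$\Pi$ which is a product $I$-bundle, each of whose components meets the
sutures. So $\Pi$ is built from a collar of part of the sutures by
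attaching neighborhoods of disjoint product disks. Decompose along these
disks, and apply Gabai's theorem \cite[Section~5]{Ga1} to the resulting
taut sutured manifold. Regluing gives an admissible foliation $\F$ of $M$
which contains $F$ and is transverse to the fibers of $\Pi$. Our
rectangles are now essential strips of bounded size. Any positive contact
structure $\xi_+$ close enough to $\F$ has slope less than $r_j$. By
Lemma~\ref{routes}, it remains to show that each $T_j\subset\bdry M$ is
passable.

Suppose that $\theta_j$ is irrational. There is $\ell$ such that every
straight segment of length $\ell$ and sufficiently small slope crosses the
middle third of $W$. Take a geodesic $c$ as in $(*)$, with $E$ large
compared to $D$ and $\kappa$ small compared to the length of $W$ divided
by $D+\ell$. Mark crossings of $c$ with middle thirds of lifts of $W$, at
intervals between $D$ and $3(D+\ell)$. From the point of $\bdry F$ nearest
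to a marked crossing, follow $\bdry F$. We arrive inside the next marked
window, where we jump back to the point nearest to $c$. This is the
required route.

Suppose that $\theta_j$ is rational, so that $r_j<0$. Shrink $W$ so that
every circle of slope $0$ meets it at most once. Let $D'$ bound the number
of lifts of $W$ that meet a set of diameter $2D$. Divide $W$, at points of
$\bdry F$, into $D'+1$ nearly equal segments $W_a$, and divide the strip
accordingly. Each route will use lifts of a single one of these substrips.
The earlier final windows on $\bdry U_i$ then cover at most $D'$ of the
$W_a$. Choose a different one, and let $c\subset\bdry U_i$ be a closed
curve covering the circle of slope $0$ through its midpoint.

Cut $c$ into arcs, each crossing between $E$ and $2E$ lifts of $W_a$,
where $E\geq D$. The number of arcs within distance $D$ of a given arc is
bounded independently of $E$ and $n$. So, if $E$ is a large constant, we
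can mark one crossing in each arc, one arc after another, so that the
marked windows miss $B_i$ and are at least $D$ apart. Form a route as
before. Since $\beta_j\to0$, for large $n$ it stays so close to $c$ that
its projection meets $W$ only in the interior of $W_a$. It therefore
misses the earlier final windows, and it has slope $0>r_j$.
\end{proof}

In the last case all the $\theta_j$ are rational. Call $T_j$
{\em positive} or {\em negative} according as $j\in J^+$ or $j\in J^-$.
Choose integral classes $\nu_j$ with $\theta_j\cdot\nu_j=1$ as the
vertical directions. A boundary leaf {\em ascends} if it moves in the
direction $\nu_j$ when followed in the direction $\theta_j$.

\begin{lemma}\label{foliation}
Suppose that all $\theta_j$ are rational and that $J\subset J^+$ is a
circuit which is not spherical. Then $N$ has an admissible foliation $\F$,
of slope $0$ on every $T_j$, with the following properties.
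\begin{enumerate}
\item A negative torus has finitely many closed leaves, and its other
leaves descend.
\item On a positive torus, each annulus complementary to the closed leaves
either consists of ascending leaves, or is crossed by the initial window
of an essential strip that ends on a positive torus.
\item Every leaf of $\F$ meets a positive torus. There is a closed leaf on
each positive torus, its {\em anchor}, such that every leaf of $\F$ which
contains a closed leaf of a negative torus meets a positive torus away
from the anchors.
\end{enumerate}
\end{lemma}

\begin{proof}
We use two facts about taut sutured manifolds. First, every nonzero
integral class in $H^1$ is dual to a groomed surface that gives a taut
decomposition \cite[Theorems~2.5 and~2.6]{Sc}. Such a surface meets each
suture in coherently oriented arcs or circles, and each component of
$R_\pm$ in arcs or in parallel, coherently oriented, nonseparating
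circles. Its closed components separate, since $b_1(Y_n)=0$, and we
discard them. Second, if there are no essential product disks, a taut
decomposition along a connected groomed surface with homologically
nontrivial boundary lowers a complexity with values in a well-ordered set.
Decompositions along product disks do not raise it
\cite[Section~4]{Ga1}, \cite[Section~4]{Sc}.

\medskip\noindent
{\em The hierarchy.} Regard the $T_j$ as toral sutures, and decompose $N$
along a surface whose class is a vector of $K$ with support $J$. Call an
annular suture {\em marked} if it lies in $\bdry N$. Its core $\gamma$
will always have slope $0$. Orient $\gamma$ as $-\theta_j$ if the
coorientation of the adjacent leaves is $\nu_j$, and as $\theta_j$
otherwise. Up to one global sign, this is the orientation of the suture.

Suppose that all marked sutures lie on tori of $J$. Decompose along a
maximal family of essential product disks, and let $Q$ be a piece which is
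not a ball. Let $\Sigma$ be $\bdry Q$ with the toral sutures removed, and
let $g$ be its total genus. We work over the ordered field $\Q(t)$, where
$t$ is a positive infinitesimal. Consider the classes
$v\in H^1(Q;\Q(t))$ which satisfy, on the toral sutures,
\begin{equation}\label{slopes}
v(\theta_j)=t\,v(\nu_j)\ \ (j\in J^-),\qquad
v(\theta_j)=-t^2\,v(\nu_j)\ \ (j\in J^+).
\end{equation}
Their restrictions to $\Sigma$ form a Lagrangian subspace $\Lambda$, of
dimension $g$.

We claim that some nonzero element of $\Lambda$ is nonnegative on all
marked cores. These cores have a directed dual graph in $\Sigma$, and
evaluation maps $\Lambda$ to the space of cycles of this graph. If the map
has a kernel, we are done. Otherwise the graph has first Betti number $g$,
all regions between the cores are planar, and the map is onto. A directed
cycle then proves the claim. If there is no directed cycle, there is a
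source. It is a planar surface in $N$ whose boundary consists of
coherently oriented curves of slope $0$ on tori of $J$. This makes $J$
spherical, contrary to our assumption.

Take such a class and clear denominators, so that $v=\sum_lt^lv_l$ with
$v_l$ integral. If $v$ vanishes on all toral sutures, take the first $v_l$
that is nonzero on $\Sigma$, and decompose along one component, with
nontrivial boundary, of a dual surface. Otherwise decompose successively
along surfaces dual to the restrictions of $v_0,v_1,v_2,\dots$. By
(\ref{slopes}), a torus first met by the surface for $v_l$ is met in
curves of slope $0$. If it is negative, all its marked sutures are crossed
negatively by the surface for $v_{l+1}$. If it is positive, they are not
crossed by that surface, and are all crossed positively by the next one.

In either case a marked suture on a torus of $J$ can only be crossed
positively, and at the end all marked sutures again lie on tori of $J$.
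The second case occurs at most $k$ times, and the first lowers the
complexity. So the process ends with balls.

\medskip\noindent
{\em The foliation.} Foliate the balls as products, and go back up the
hierarchy by Gabai's construction \cite[Section~5]{Ga1}, \cite{Ga2}. After
regluing a groomed surface $S$, the boundary has a step along each
component of $\bdry S\cap R_\pm$. One attaches infinitely many layers over
each component of $R_\pm$ met by $S$, so that the leaves through the steps
spiral onto it. The holonomy of a circular step is passed on to the next
step, and the layers are products near the boundary circles of $R_\pm$
that miss $S$. If the thicknesses decrease geometrically, the plane field
is Lipschitz. On a marked suture that is not crossed, this adds only
closed leaves. On one that is crossed, all interior leaves ascend or
descend, according to the sign of the crossing. This proves (1).

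We reglue product disks without spiraling, one at a time, by matching the
foliations on their two copies. If exactly one side of the disk lies on a
marked suture, we choose the matching so that no leaf of that suture
descends. If both do, the disk extends to a strip that crosses both
sutures. It is essential, because the disk is essential and the leaves of
a taut foliation are $\pi_1$-injective, also relative to the boundary.
This proves (2), once we know (3), which implies tautness.

As anchor of a positive torus, take a boundary curve of the first
decomposing surface that meets it. Call a leaf {\em good} if it meets a
positive torus away from the anchors. A leaf that spirals onto a leaf
meeting a positive torus is good. We show by induction down the hierarchy
that the leaves containing $R_\pm$ meet positive tori, and that the leaves
through the interior of an annular suture are good. This is clear after
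the first decomposition, and is preserved by product disks.

Let $S'$ be a component of a later groomed surface. If it meets $R_\pm$ or
an annular suture, its leaf is good. Otherwise its boundary lies on toral
sutures, and $S'$ belongs to the surface for some $v_l$. The class
$v_{l+1}$ vanishes on $\bdry S'$. By (\ref{slopes}) it is zero on the
boundary curves on positive tori, and has one strict sign on those on
negative tori. So $\bdry S'$ lies on positive tori only. Next, a leaf
through the interior of a new annular suture runs all the way around it.
So it passes through an old annular suture, a step, or a new marked
suture. In the first two cases it is good. In the third it is good either
by definition or, on a negative torus, because it spirals onto a leaf that
is good. This completes the induction. Every leaf contains a component of
some $R_\pm$ or passes through one of the balls, so (3) follows.
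\end{proof}

\begin{lemma}\label{nonspherical}
Suppose that all $\theta_j$ are rational, and that some circuit contained
in $J^+$ or in $J^-$ is not spherical. Then $Y_n$ carries a universally
tight contact structure for large $n$.
\end{lemma}

\begin{proof}
Choose the orientation so that the circuit lies in $J^+$. Take $M=N$, with
the foliation of Lemma~\ref{foliation}, which does not depend on $n$.

By (1) and (3), we can join the closed leaves of the negative tori to
positive tori by disjoint embedded strips that miss the anchors. Take a
positive contact structure close to $\F$, and shift it downwards by a
fixed amount in the initial windows. Call the result $\xi_+$. On a
negative torus the return map now moves every point down by a definite
amount, so the slope is at most a fixed negative number. On a positive
torus the return map is still close to that of $\F$ near the anchor. So
the slope is as close to $0$ as we wish, if the approximation is good
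enough. For each large $n$ we can thus arrange that $\slope(\xi_+)<r_j$
for all $j$.

Every closed leaf $c$ of a positive torus meets the interior of the
initial window of an embedded essential strip that ends on a positive
torus. If the leaf of $\F$ through $c$ is compact, it is not a disk or an
annulus, and we thicken an essential arc from $c$ to itself. Suppose that
it is not compact. By (3) and the compactness of $N$, each of its points
is within a bounded leafwise distance of a positive torus. So it has
another boundary component on a positive torus, and we thicken an arc
leading there.

Using these strips, a route can pass from a closed leaf to any nearby
closed leaf, and back. By (2) it can also cross each complementary annulus
upwards. Either it makes a single jump, or it jumps onto an ascending
leaf, follows it, and jumps onto the upper boundary. By compactness,
finitely many such moves lead from the anchor once around the torus in the
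direction $\nu_j$. Let the family of strips consist of those used in these
moves.

Each leaf segment can be prolonged by any number of turns. So, given $D$,
for every sufficiently large integer $a$ there is such a path in the class
$\nu_j+a\theta_j$ whose jumps are at least $D$ apart. By concatenating
lifts of these paths, we can follow any closed geodesic on $\bdry U_i$
with slope in $[\kappa,2\kappa]$ within a bounded distance, where $\kappa$
is a small constant. By $(*)$, the positive tori are passable. The
negative tori contain no window of the family, and on them $\F$ has slope
$0>r_j$. Lemma~\ref{routes} now applies.
\end{proof}

\end{document}
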